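\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\str}{str}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\title{{\bf On the optimality of measured descent in $L_1$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that whenever $\lambda$ exceeds a universal constant and $n\geq\lambda$, there is an $n$-point metric space with doubling constant at most $\lambda$ that requires distortion $\Omega(\sqrt{\log\lambda\log n})$ in $L_1$. Thus measured descent and the scale-gluing lemma remain optimal when the target is enlarged from Hilbert space to $L_1$. This confirms a prediction of Naor and Young. Jaffe, Lee, and Moharrami proved the corresponding statement in $L_p$ for each fixed $p>1$, but for $p=1$ it was known only when $\lambda=O(1)$ or $\lambda=n^{\Omega(1)}$.

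More generally, for every $p\in[1,\infty)$, we prove that the largest $L_p$ distortion of such a space is
$$\Theta\left((\log n)^{1/q}\Big(1+\frac{\log\lambda}{q}\Big)^{1-1/q}\right),\qquad q=\max\{p,2\},$$
with constants independent of $n$, $\lambda$, and $p$. A single space is extremal for all $p$ at once.
\end{abstract}

\section{Introduction}

Consider a finite metric space that is low-dimensional at every location and every scale. How well does it embed into $L_1$? Embeddings into $L_1$ govern multi-commodity flow-cut gaps and the rounding of relaxations of Sparsest Cut \cite{LLR95,AR98}. Yet the best general bounds for this question come from embedding into Hilbert space, which is only a small subspace of $L_1$. We show that, in the worst case, this detour costs no more than a constant factor.

\medskip

Let $(X,d)$ be an $n$-point metric space with doubling constant $\lambda$. (Definitions are collected in Section~\ref{sec:prelims}.) Say that {\em every scale of $X$ is $\alpha$-Euclidean} if for each $k\in\Z$ there is a non-expansive map from $X$ to $L_2$ that sends all pairs at distance at least $2^k$ to pairs at distance at least $2^k/\alpha$. This always holds with $\alpha=O(\log\lambda)$ \cite{GKL03}. The measured descent method of Krauthgamer, Lee, Mendel, and Naor \cite{KLMN05} embeds $X$ into $L_2$, and hence into $L_1$, with distortion $O(\sqrt{\log\lambda\log n})$. Lee's gluing lemma \cite{Lee05} gives the more general bound $O(\sqrt{\alpha\log n})$.

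Jaffe, Lee, and Moharrami \cite{JLM11} showed that both bounds are tight in $L_2$. For each fixed $p>1$, they obtained the lower bound $C(p)(\log n)^{1/q}(\log\lambda)^{1-1/q}$ in $L_p$, where $q=\max\{p,2\}$. Their proof rests on uniform convexity. Its constant $C(p)$ tends to $0$ as $p\to1$, and it gives no information about $L_1$.

In $L_1$, expanders give the lower bound $\Omega(\log\lambda)$ \cite{LLR95,AR98}, which is tight when $\lambda=n^{\Omega(1)}$. The case $\lambda=O(1)$ is much harder. Cheeger, Kleiner, and Naor \cite{CKN11} proved a lower bound of $(\log n)^{\Omega(1)}$, Lee and Sidiropoulos \cite{LS11} improved this to $\Omega(\sqrt{\log n/\log\log n})$, and Naor and Young \cite{NY18} reached the optimal $\Omega(\sqrt{\log n})$ using the $5$-dimensional Heisenberg group. For intermediate $\lambda$, we know of no earlier lower bound better than $\Omega(\max\{\log\lambda,\sqrt{\log n}\})$. When $\log\lambda=\sqrt{\log n}$, for instance, this leaves the answer between $(\log n)^{1/2}$ and $(\log n)^{3/4}$. Naor and Young \cite[\S1.2]{NY18} predicted that the upper bound is sharp in $L_1$ throughout the range of $\lambda$, and suggested that this might be proved by incorporating their theorem into the argument of \cite{JLM11}.

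We prove their prediction for all $\lambda$ above a universal constant. We also remove the unspecified dependence on $p$ from the problem, by giving upper and lower bounds that match up to universal constants for all $p\in[1,\infty)$. For $\lambda=n$, the resulting formula is Matou\v{s}ek's bound $\Theta(1+(\log n)/p)$ for general metrics \cite{Mat97}.

\medskip
\noindent
{\bf Construction and analysis.} As in \cite{JLM11}, we insert an expander at every scale of a multi-scale example. The difference is that we do not follow the stretch of an edge from one scale to the next. Instead we prove a general amplification theorem (Theorem~\ref{thm:amplify}): from {\em any} space $M$ with bounded doubling constant, it builds a space $X$ with $\log\lambda(X)=O(m)$ whose $L_1$ distortion is $\Omega(m)$ times that of $M$. The theorem of Naor and Young is then used as a black box.

Let $\Gamma$ be a bipartite expander with about $2^m$ vertices. View each edge as a copy of $[-1,1]$, so that the two sides of $\Gamma$ lie at heights $-1$ and $1$. For each scale $j$ we choose a Lipschitz function $h_j:M\to[-1,1]$. A point of $X$ consists of a point $x\in M$ together with, for every $j$, a point of $\Gamma$ at height $h_j(x)$. Each choice of one edge of $\Gamma$ per scale determines a copy of $M$ in $X$, which we call a sheet. (Spaces made of sheets that branch at all scales also appear in \cite{Laakso,LS11}.)

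Given an embedding of $X$, we average it over the sheets to obtain an embedding of $M$, with at most twice the Lipschitz constant. If $h_j(x)=-1$ and $h_j(y)=1$, then the lifts of $x$ and $y$ to a random sheet lie over the two ends of a random edge of $\Gamma$. The Poincar\'e inequality for expanders therefore forces their images to be $\Omega(m)$ times farther apart, on average, than the length of that edge. By arranging for this to happen for every pair $x,y$, with $j$ the scale of $d(x,y)$, we gain a factor of $m$ in Section~\ref{sec:LB}.

The difficulty is to keep $X$ doubling. If the sheets branch at many scales near one point, then small balls around that point are hard to cover. In Section~\ref{sec:heights} we construct the functions $h_j$ from coarse to fine, and force $h_j$ toward $0$ near the places where a coarser scale branches. At height $0$ we are in the middle of an edge, where there is no branching. This plays the role of the tails in Laakso's graphs and in \cite{JLM11}. Randomizing the branching locations ensures that any given pair $x,y$ is unaffected with constant probability.

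Finally, we take $M$ to be a ball of radius $2^k$ in the Heisenberg group. Then $\log|X|=O(mk)$ and $\log\lambda(X)=O(m)$, while the $L_1$ distortion of $X$ is $\Omega(m\sqrt k)$, as required. Section~\ref{sec:Lp} treats the other values of $p$. Section~\ref{sec:UB} proves the matching upper bound by a variant of measured descent, in which only the dependence on $p$ goes beyond \cite{KLMN05}.

\subsection{Preliminaries}
\label{sec:prelims}

Logarithms are natural unless a base is indicated. We write $A\lesssim B$ or $B\gtrsim A$ if $A\leq CB$ for a universal constant $C$, and $A\approx B$ if $A\lesssim B\lesssim A$. In particular, implicit constants never depend on $p$. Expectations over finite sets are with respect to the uniform measure.

Balls are closed: $B(x,r)=\{y:d(x,y)\leq r\}$. The {\em doubling constant} $\lambda(X)$ is the least $\lambda$ such that each ball in $X$ is covered by $\lambda$ balls of half its radius. For finite spaces, open balls give the same constant. If $Y\subseteq X$ then $\lambda(Y)\leq\lambda(X)^2$. If $X$ is finite and $|X|\geq2$, then $\lambda(X)\geq2$, and the {\em aspect ratio} $\Phi(X)$ is the ratio of the largest to the smallest nonzero distance in $X$.

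\medskip
\noindent
{\bf Embeddings and distortion.} The distortion of an injective map $f$ between metric spaces is $\|f\|_\Lip\|f^{-1}\|_\Lip$. We call $f$ {\em non-expansive} if $\|f\|_\Lip\leq1$ and {\em non-contracting} if $\|f^{-1}\|_\Lip\leq1$. The least distortion of an embedding of $X$ into an $L_p$ space is denoted $c_p(X)$. For $1\leq p\leq2$, the space $L_2$ embeds isometrically in $L_p$, and $L_p$ embeds isometrically in $L_1$. Hence
\begin{equation}\label{eq:monotone}
c_1(X)\leq c_p(X)\leq c_2(X)\qquad(1\leq p\leq2).
\end{equation}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a universal constant $\lambda_0$ such that the following holds whenever $\lambda_0\leq\lambda\leq n$. For $p\in[1,\infty)$, put $q=\max\{p,2\}$ and
$$D_p(n,\lambda)=(\log n)^{1/q}\Big(1+\frac{\log\lambda}{q}\Big)^{1-1/q}.$$
\begin{enumerate}
\item[(a)] There is an $n$-point metric space $X$ with $\lambda(X)\leq\lambda$ such that $c_p(X)\gtrsim D_p(n,\lambda)$ for all $p\in[1,\infty)$. In particular,
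$$c_1(X)\gtrsim\sqrt{\log\lambda\log n}.$$
\item[(b)] Every $n$-point metric space $X$ with $\lambda(X)\leq\lambda$ satisfies $c_p(X)\lesssim D_p(n,\lambda)$ for all $p\in[1,\infty)$.
\end{enumerate}
\end{theorem}

We do not optimize $\lambda_0$. If one asks only for $\lambda(X)\lesssim\lambda$, as in \cite{JLM11}, then the theorem covers all $2\leq\lambda\leq n$.

\begin{corollary}\label{cor:gluing}
There is a universal constant $\alpha_0$ such that whenever $\alpha_0\leq\alpha\leq\log n$, there is an $n$-point metric space $X$ for which every scale is $\alpha$-Euclidean, and yet $c_1(X)\gtrsim\sqrt{\alpha\log n}$.
\end{corollary}

\begin{proof}
By \cite{GKL03}, there is a universal $C\geq1$ such that every scale of $X$ is $(C\log\lambda(X))$-Euclidean. Set $\alpha_0=C\log\lambda_0$, and apply Theorem~\ref{thm:main}(a) with $\lambda=e^{\alpha/C}$.
\end{proof}

\section{Metric construction}

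\subsection{Unions and random partitions}
\label{sec:tools}

Let $X_1,\ldots,X_T$ be finite metric spaces, and let $\Lambda>0$ be at least as large as all of their diameters. We write $X_1\sqcup\cdots\sqcup X_T$ for their disjoint union, in which each piece keeps its metric, and points of $X_t$ and $X_{t'}$ are at distance $\Lambda|t-t'|$ for $t\neq t'$. This is a metric space.

\begin{observation}\label{obs:union}
$\lambda(X_1\sqcup\cdots\sqcup X_T)\leq3\max_t\lambda(X_t)$.
\end{observation}

\begin{proof}
Consider a ball of radius $R$. If $R<\Lambda$, it lies in one piece. If $\Lambda\leq R<2\Lambda$, it meets at most three pieces, each of diameter at most $R$. If $R\geq2\Lambda$, then balls of radius $R$ and $R/2$ are unions of pieces, indexed by the integers within distance $\lfloor R/\Lambda\rfloor$ and $\lfloor R/(2\Lambda)\rfloor$ of a center, respectively. Three balls of the second kind cover one of the first.
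\end{proof}

For a partition $P$ of $X$, let $P(x)$ be the cluster containing $x$, and put $\partial_P(x)=d(x,X\setminus P(x))$, with $d(x,\emptyset)=\infty$. As in \cite{Rao99}, we obtain Lipschitz functions by attaching signs to clusters.

\begin{observation}\label{obs:signs}
For every $a>0$, the function $\min\{a,\partial_P\}$ is $1$-Lipschitz. If $w$ is $1$-Lipschitz with $0\leq w\leq\partial_P$, and $\sigma:P\to\{-1,1\}$ is arbitrary, then $x\mapsto\sigma(P(x))w(x)$ is $2$-Lipschitz.
\end{observation}

\begin{proof}
Both statements are clear for two points in the same cluster. For $x,y$ in different clusters, use $\partial_P(x),\partial_P(y)\leq d(x,y)$.
\end{proof}

The next lemma uses the partition of Calinescu, Karloff, and Rabani \cite{CKR05} and the analysis of Mendel and Naor \cite{MN07}. We include the proof for completeness.

\begin{lemma}\label{lem:partition}
Let $X$ be a finite metric space and $\Delta>0$. Suppose that $N\subseteq X$ satisfies $d(x,N)\leq\Delta/8$ for all $x\in X$. Then there is a random partition $P$ of $X$ into clusters of diameter at most $\Delta$ such that for all $x\in X$ and $0\leq s\leq\Delta/8$,
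\begin{equation}\label{eq:padding}
\Pr[\partial_P(x)>s]\geq\left(\frac{|N\cap B(x,\Delta/8)|}{|N\cap B(x,\Delta)|}\right)^{8s/\Delta}.
\end{equation}
In particular, $N$ can be chosen so that for all such $x$ and $s$,
\begin{equation}\label{eq:paddingnet}
\Pr[\partial_P(x)>s]\geq\lambda(X)^{-32s/\Delta}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $r\in[\Delta/4,\Delta/2]$ uniformly and, independently, a uniformly random ordering of $N$. Assign each point of $X$ to the first element of $N$ within distance $r$ of it, and let $P$ be the resulting partition. If the first element of $N\cap B(x,r+s)$ lies in $B(x,r-s)$, then all of $B(x,s)$ is assigned to it. Given $r$, this has probability $e^{g(r-s)-g(r+s)}$, where $g(a)=\log|N\cap B(x,a)|$. Since $g$ is nondecreasing,
$$
\E\,[g(r+s)-g(r-s)]=\frac4\Delta\left(\int_{\Delta/2-s}^{\Delta/2+s}g-\int_{\Delta/4-s}^{\Delta/4+s}g\right)\leq\frac{8s}{\Delta}\big(g(\Delta)-g(\Delta/8)\big).
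$$
Jensen's inequality gives \eqref{eq:padding}. For \eqref{eq:paddingnet}, let $N$ be a maximal set whose pairwise distances exceed $\Delta/8$. The ball $B(x,\Delta)$ is covered by $\lambda(X)^4$ balls of radius $\Delta/16$, and each of these contains at most one point of $N$.
\end{proof}

\subsection{Height functions}
\label{sec:heights}

Fix a finite metric space $(M,d)$ with $|M|\geq2$, and set
$$K=\lambda(M),\qquad\beta=512\log K,\qquad r_j=33^j,\qquad\ell=\lceil\log_{33}(2\Phi(M))\rceil.$$
Rescale $M$ so that its smallest nonzero distance is $2\beta r_1$. All nonzero distances then lie in $(\beta r_1,\beta r_{\ell+1}]$.

Independently for each $j\in\{1,\ldots,\ell\}$, choose a partition $P_j$ of $M$ as in \eqref{eq:paddingnet} with $\Delta=\beta r_j$. Give its clusters independent uniform signs $\sigma_j(C)\in\{-1,1\}$, and choose an independent uniform threshold $\rho_j\in[r_j,2r_j]$. For $j=\ell,\ell-1,\ldots,1$, in this order, define
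\begin{align}
w_j(x)&=\min\Big\{3r_j,\ \partial_{P_j}(x),\ \min_{i>j}|w_i(x)-\rho_i|\Big\},\label{eq:w}\\
h_j(x)&=\sigma_j(P_j(x))\,\min\{1,\,w_j(x)/\rho_j\}.\nonumber
\end{align}
The last term in \eqref{eq:w} is omitted when $j=\ell$. We call an outcome of these choices a {\em height system}. The sheets at scale $j$ will branch where $w_j$ crosses the level $\rho_j$.

\begin{lemma}\label{lem:heights}
Every height system has the following properties.
\begin{enumerate}
\item[(H1)] For each $j$, the function $w_j$ is $1$-Lipschitz and $\rho_jh_j$ is $2$-Lipschitz.
\item[(H2)] For every $x\in M$ and $R>0$, at most one index $j$ satisfies both $\rho_j>2R$ and $|w_j(x)-\rho_j|\leq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (H1) follows from Observation~\ref{obs:signs} by downward induction on $j$. If two indices $j<i$ satisfied the conditions in (H2), then \eqref{eq:w} would give
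$$R\geq|w_i(x)-\rho_i|\geq w_j(x)\geq\rho_j-R>R.\qedhere$$
\end{proof}

\begin{definition}\label{def:separate}
A height system {\em separates} the ordered pair $(x,y)$ if for some $j$,
$$h_j(x)=-1,\qquad h_j(y)=1,\qquad\rho_j\geq\frac{d(x,y)}{33\beta}.$$
\end{definition}

\begin{lemma}\label{lem:separate}
Let $T=\lceil256\log|M|\rceil$. There exist $T$ height systems such that every ordered pair of distinct points of $M$ is separated by at least $T/16$ of them.
\end{lemma}

\begin{proof}
Fix $x\neq y$, and choose $j\in\{1,\ldots,\ell\}$ with $\beta r_j<d(x,y)\leq\beta r_{j+1}$. Then $\rho_j\geq d(x,y)/(33\beta)$ and $P_j(x)\neq P_j(y)$ in every outcome. Let $z\in\{x,y\}$. By \eqref{eq:paddingnet} with $s=2r_j$,
$$\Pr[\partial_{P_j}(z)\leq2r_j]\leq1-K^{-64/\beta}=1-e^{-1/8}\leq\tfrac18.$$
For each $i$, the threshold $\rho_i$ is independent of $w_i(z)$ and is uniform on an interval of length $r_i$. Therefore
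$$\Pr\Big[\min_{i>j}|w_i(z)-\rho_i|<2r_j\Big]\leq\sum_{i>j}\frac{4r_j}{r_i}\leq\frac18.$$
So with probability at least $1/2$, both $w_j(x)$ and $w_j(y)$ are at least $2r_j\geq\rho_j$. This event does not involve the signs. Conditioned on it, we have $h_j(x)=-1$ and $h_j(y)=1$ with probability $1/4$. Thus a random height system separates $(x,y)$ with probability at least $1/8$.

Now take $T$ independent height systems. By Hoeffding's inequality, the probability that fewer than $T/16$ of them separate $(x,y)$ is at most $e^{-T/128}\leq|M|^{-2}$. There are fewer than $|M|^2$ ordered pairs of distinct points, so a union bound completes the proof.
\end{proof}

\subsection{A branched $M$}
\label{sec:branched}

Fix an integer $m\geq4$. Let $G=(V,E)$ be a $3$-regular expander on $2^m$ vertices, with spectral gap bounded below by a universal constant (see \cite{HLW06}). Its path metric $d_G$ has diameter $O(m)$. Put
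$$\cE=\{(u,v)\in V\times V:\ u=v\ \text{ or }\ \{u,v\}\in E\},$$
so that $|\cE|=2^{m+2}$. The metric graph $\Gamma$ has two vertices $v^-,v^+$ for each $v\in V$, and an edge of length $2$ from $u^-$ to $v^+$ for each $(u,v)\in\cE$. Up to scaling, these are the edges between two consecutive layers of the stretched graph of \cite{JLM11}.

We regard edges as closed segments, and their interior points as points of $\Gamma$. The points of the edge $e=(u,v)$ are written $[e,s]$ for $s\in[-1,1]$, where $[e,-1]=u^-$ and $[e,1]=v^+$. We call $s$ the {\em height} of $[e,s]$. The graph $\Gamma$ is $4$-regular, and its path metric satisfies
\begin{equation}\label{eq:Gamma}
\diam(\Gamma)\lesssim m,\qquad d_\Gamma(u^-,v^-)\geq2d_G(u,v),\qquad d_\Gamma([e,s],[e,s'])\leq|s-s'|.
\end{equation}

\begin{definition}[Branched space]
Given a height system on $M$, let
$$Y=\big\{(x,g_1,\ldots,g_\ell)\in M\times\Gamma^\ell:\ g_j\text{ has height }h_j(x)\text{ for every }j\big\},$$
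with the metric
$$d_Y\big((x,g),(x',g')\big)=\max\Big\{d(x,x'),\ \max_j\rho_j\,d_\Gamma(g_j,g_j')\Big\}.$$
For $\omega\in\cE^\ell$, the {\em sheet} $\iota_\omega:M\to Y$ is the map
$$\iota_\omega(x)=\big(x,[\omega_1,h_1(x)],\ldots,[\omega_\ell,h_\ell(x)]\big).$$
\end{definition}

The sheets cover $Y$, so $|Y|\leq|M|\,2^{(m+2)\ell}$. By (H1) and \eqref{eq:Gamma}, each sheet satisfies
\begin{equation}\label{eq:sheet}
d(x,y)\leq d_Y(\iota_\omega(x),\iota_\omega(y))\leq2d(x,y).
\end{equation}

\begin{claim}\label{claim:doubling}
For every height system, $\log\lambda(Y)\lesssim m+\log K$.
\end{claim}

The claim is an immediate consequence of the next two lemmas. Fix a point $\xi=(x,g_1,\ldots,g_\ell)\in Y$ and a radius $R>0$. Let $S_j\subseteq\Gamma$ be the set of values that the coordinate $g'_j$ takes as $(x',g')$ ranges over $B(\xi,R)$, and let $N_j$ be the least number of edges of $\Gamma$ whose union contains $S_j$. Note that $S_j$ lies in the ball of radius $R/\rho_j$ about $g_j$. Finally, set
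$$J=\{j:\ \rho_j\diam(\Gamma)>R/2\}.$$

\begin{lemma}
The ball $B(\xi,R)$ is covered by $K^4\prod_{j\in J}N_j$ balls of radius $R/2$.
\end{lemma}

\begin{proof}
Cover $B(x,R)\subseteq M$ by $K^4$ balls of radius $R/16$, and for each $j\in J$ cover $S_j$ by $N_j$ edges. Label each point $(x',g')\in B(\xi,R)$ by one of these balls containing $x'$ and, for each $j\in J$, by one of these edges $e_j$ containing $g'_j$. Necessarily $g'_j=[e_j,h_j(x')]$.

Suppose that $(x',g')$ and $(x'',g'')$ have the same label. Then $d(x',x'')\leq R/8$. For $j\in J$, (H1) gives
$$\rho_jd_\Gamma(g'_j,g''_j)\leq\rho_j|h_j(x')-h_j(x'')|\leq R/4.$$
For $j\notin J$, we have $\rho_jd_\Gamma(g'_j,g''_j)\leq R/2$ by the definition of $J$. Hence each label class has diameter at most $R/2$, and lies in the ball of radius $R/2$ about any of its points.
\end{proof}

\begin{lemma}
We have $\sum_{j\in J}\log N_j\lesssim m$.
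\end{lemma}

\begin{proof}
Consider first the indices $j\in J$ with $\rho_j\leq2R$. A geodesic of length at most $\tau$ in $\Gamma$ contains at most $1+\tau/2$ vertices, and each edge meets six other edges. So a ball of radius $\tau$ meets at most $7^{1+\tau/2}$ edges. Taking $\tau=R/\rho_j\geq1/2$ gives $\log N_j\lesssim R/\rho_j$. Since $\rho_{j+1}\geq16\rho_j$, and $R/\rho_j<2\diam(\Gamma)$ for $j\in J$, these terms sum to $O(\diam(\Gamma))=O(m)$.

Now suppose that $\rho_j>2R$. There are three cases.
\begin{itemize}
\item If $w_j(x)>\rho_j+R$, then $|h_j|=1$ on $B(x,R)$ by (H1). So $S_j$ consists of vertices within distance $1/2$ of the vertex $g_j$. Hence $S_j=\{g_j\}$ and $N_j=1$.
\item If $w_j(x)<\rho_j-R$, then the distance from $g_j$ to the nearest vertex is $1-w_j(x)/\rho_j>R/\rho_j$. So $S_j$ lies in a single edge, and again $N_j=1$.
\item Otherwise $|w_j(x)-\rho_j|\leq R$. By (H2) this happens for at most one $j$, which contributes at most $\log|\cE|\lesssim m$.\qedhere
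\end{itemize}
\end{proof}

\section{Lower bound}
\label{sec:LB}

We will use Matou\v{s}ek's Poincar\'e inequality for expanders \cite{Mat97}: for every $p\in[1,\infty)$ and every $g:V\to L_p$,
\begin{equation}\label{eq:poincare}
\Big(\E_{u,v\in V}\|g(u)-g(v)\|_p^p\Big)^{1/p}\lesssim p\,\Big(\E_{\{u,v\}\in E}\|g(u)-g(v)\|_p^p\Big)^{1/p}.
\end{equation}
It implies that if one side of $\Gamma$ is spread out, then the edges of $\Gamma$ are long, wherever the other side is placed.

\begin{lemma}\label{lem:edges}
Let $p\in[1,\infty)$ and $\rho>0$. Suppose that $g_-,g_+:V\to L_p$, and that $\|g_-(u)-g_-(v)\|_p\geq\rho\,d_G(u,v)$ for all $u,v\in V$. Then
$$A:=\Big(\E_{(u,v)\in\cE}\|g_-(u)-g_+(v)\|_p^p\Big)^{1/p}\gtrsim\frac{m\rho}{p}.$$
\end{lemma}

\begin{proof}
The pairs $(v,v)$ form one quarter of $\cE$, and the oriented edges of $G$ form the rest. Writing $g_-(u)-g_-(v)=(g_-(u)-g_+(v))+(g_+(v)-g_-(v))$ and using Minkowski's inequality, we get
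$$\Big(\E_{\{u,v\}\in E}\|g_-(u)-g_-(v)\|_p^p\Big)^{1/p}\leq(4/3)^{1/p}A+4^{1/p}A\leq6A.$$
A ball of radius $m-3$ in $G$ has at most $3\cdot2^{m-3}$ vertices, so $\E_{u,v\in V}\,d_G(u,v)\geq\frac58(m-2)\geq m/4$. Applying \eqref{eq:poincare} to $g_-$ now gives $m\rho/4\lesssim pA$.
\end{proof}

We can now prove the amplification theorem.

\begin{theorem}\label{thm:amplify}
Let $M$ be a finite metric space with $|M|\geq2$, and let $m\geq4$ be an integer. There is a finite metric space $X$ with
$$\log\lambda(X)\lesssim m+\log\lambda(M),\qquad\log|X|\lesssim\log|M|+m\log(2\Phi(M)),$$
such that for every $p\in[1,\infty)$,
$$c_p(X)\gtrsim\left(1+\frac{m}{p\log\lambda(M)}\right)c_p(M).$$
\end{theorem}

\begin{proof}
Take the $T$ height systems of Lemma~\ref{lem:separate}. Let $Y_1,\ldots,Y_T$ be their branched spaces, with sheets $\iota^t_\omega:M\to Y_t$, and put $X=Y_1\sqcup\cdots\sqcup Y_T$. The bound on $\lambda(X)$ follows from Claim~\ref{claim:doubling} and Observation~\ref{obs:union}. The bound on $|X|$ follows from $|X|\leq T|M|\,2^{(m+2)\ell}$. By \eqref{eq:sheet}, we have $c_p(X)\geq c_p(M)/2$, which accounts for the term $1$ in the last inequality of the theorem.

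Let $f:X\to L_p$ be non-contracting and $D$-Lipschitz. Give $\Omega=\{1,\ldots,T\}\times\cE^\ell$ the uniform probability measure, and define a map $F$ from $M$ into the $L_p$ space $L_p(\Omega;L_p)$ by
$$F(x)(t,\omega)=f(\iota^t_\omega(x)).$$
By \eqref{eq:sheet}, $F$ is $2D$-Lipschitz.

Fix distinct $x,y\in M$. Consider an index $t$ whose height system separates $(x,y)$, and let $j$ be as in Definition~\ref{def:separate}. Fix all the edges $\omega_i$ with $i\neq j$, and let $\omega_j=(u,v)$ range over $\cE$. Since $h_j(x)=-1$, the $j$th $\Gamma$-coordinate of $\iota^t_\omega(x)$ is $u^-$. So this point depends only on $u$, and we call it $\xi_u$. Similarly, since $h_j(y)=1$, the point $\iota^t_\omega(y)$ depends only on $v$, and we call it $\eta_v$. For all $u,u'\in V$,
$$\|f(\xi_u)-f(\xi_{u'})\|_p\geq d_X(\xi_u,\xi_{u'})\geq2\rho_j\,d_G(u,u').$$
Lemma~\ref{lem:edges}, with $g_-(u)=f(\xi_u)$ and $g_+(v)=f(\eta_v)$, therefore yields a universal $c>0$ such that
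$$\E_{\omega_j\in\cE}\,\big\|f(\iota^t_\omega(x))-f(\iota^t_\omega(y))\big\|_p^p\geq\Big(\frac{cm\rho_j}{p}\Big)^p\geq\Big(\frac{cm\,d(x,y)}{33\beta p}\Big)^p.$$
Average over the other $\omega_i$, and then over $t$. At least $T/16$ of the systems separate $(x,y)$, so
$$\|F(x)-F(y)\|\geq16^{-1/p}\,\frac{cm\,d(x,y)}{33\beta p}\gtrsim\frac{m}{p\log\lambda(M)}\,d(x,y).$$
Thus $c_p(M)\lesssim Dp\log\lambda(M)/m$, which completes the proof.
\end{proof}

Let $\mathbb H^5_\Z$ be the discrete Heisenberg group. It is generated by $a_1,b_1,a_2,b_2,c$, subject to the relations that $[a_1,b_1]=[a_2,b_2]=c$ and that all other pairs of generators commute. Equip it with the word metric given by $a_1^{\pm1},b_1^{\pm1},a_2^{\pm1},b_2^{\pm1}$, and let $\cB_r$ be the ball of radius $r$ about the identity, with the induced metric. It is classical that $|\cB_r|\approx r^6$ for $r\geq1$. Consequently the group is doubling, and $\lambda(\cB_r)\lesssim1$.

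\begin{theorem}[Naor and Young \cite{NY18}]\label{thm:NY}
For every $r\geq2$, we have $c_1(\cB_r)\gtrsim\sqrt{\log r}$.
\end{theorem}

Applying Theorem~\ref{thm:amplify} to $M=\cB_{2^k}$, whose aspect ratio is at most $2^{k+1}$, gives our $L_1$ examples.

\begin{corollary}\label{cor:L1}
For all integers $m\geq4$ and $k\geq1$, there is a metric space $X$ with $\log\lambda(X)\lesssim m$, $\log|X|\lesssim mk$, and $c_1(X)\gtrsim m\sqrt k$.
\end{corollary}

\subsection{Extension to other $L_p$ spaces}
\label{sec:Lp}

The space in Theorem~\ref{thm:amplify} does not depend on $p$. So it suffices to find a base $M$ that embeds badly in every $L_p$, with constants independent of $p$. Heisenberg balls serve for $p\leq2$, and we use Laakso graphs for $p\geq2$.

Let $\cL_0$ be a single edge. The graph $\cL_k$ is obtained from $\cL_{k-1}$ by replacing each edge $st$ with the six edges $sa,ab,ab',bz,b'z,zt$, where $a,b,b',z$ are new vertices. We give the vertex set of $\cL_k$ the unweighted path metric. It has $O(6^k)$ points and diameter $4^k$, and $\lambda(\cL_k)\lesssim1$ \cite{Laakso,Lang}. The following bound is standard (see \cite{GKL03,LN04}). We repeat the argument to check that the constant is uniform in $p$.

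\begin{lemma}\label{lem:laakso}
For $p\geq2$, we have $c_p(\cL_k)\geq(1+k/2)^{1/p}$.
\end{lemma}

\begin{proof}
Clarkson's inequality implies that any $y_1,y_2,y_3,y_4\in L_p$ satisfy
$$\|y_1-y_3\|_p^p+\|y_2-y_4\|_p^p\leq2^{p-2}\sum_{i=1}^4\|y_i-y_{i+1}\|_p^p,$$
where $y_5=y_1$ (see \cite[\S3.1]{JLM11}). Let $f:\cL_k\to L_p$ be non-contracting, and write $\str(x,y)=\|f(x)-f(y)\|_p/d(x,y)$.

Consider an edge $st$ of $\cL_i$ with $i<k$, and let $S$ be the largest value of $\str$ on the six edges that replace it. In $\cL_k$, these six pairs are at a common distance $\delta$, while $d(a,z)=d(b,b')=2\delta$ and $d(s,t)=4\delta$. Applying the inequality above to the images of $a,b,z,b'$ gives $\str(a,z)^p+1\leq S^p$. By the triangle inequality and convexity,
$$\str(s,t)^p\leq\Big(\frac{S+\str(a,z)}{2}\Big)^p\leq S^p-\frac12.$$
Iterating $k$ times, starting from $\cL_0$, we find an edge of $\cL_k$ with $\str^p\geq1+k/2$.
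\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
For $k\geq1$, let $M_k=\cB_{2^k}\sqcup\cL_k$, with $\Lambda=4^k$. Then $\lambda(M_k)\lesssim1$, $\log|M_k|\lesssim k$, and $\Phi(M_k)\leq4^k$. Moreover, $c_p(M_k)\gtrsim k^{1/q}$ for all $p\in[1,\infty)$. For $p\leq2$ this follows from Theorem~\ref{thm:NY} and \eqref{eq:monotone}, and for $p\geq2$ from Lemma~\ref{lem:laakso}. By Theorem~\ref{thm:amplify}, there is a universal $C\geq1$ such that for all integers $m\geq4$ and $k\geq1$, some space $X_{m,k}$ satisfies
$$\log\lambda(X_{m,k})\leq Cm,\qquad\log|X_{m,k}|\leq Cmk,\qquad c_p(X_{m,k})\gtrsim\Big(1+\frac mq\Big)k^{1/q}\quad\text{for all }p.$$

Set $\lambda_0=e^{8C}$. Given $\lambda_0\leq\lambda\leq n$, choose
$$m=\left\lfloor\frac{\log\lambda}{2C}\right\rfloor\geq4,\qquad k=\left\lfloor\frac{\log n}{Cm}\right\rfloor\geq2.$$
Then $|X_{m,k}|\leq n$ and $\lambda(X_{m,k})\leq\sqrt\lambda$. Let $X$ be the union, in the sense of Section~\ref{sec:tools}, of $X_{m,k}$ with $n-|X_{m,k}|$ one-point spaces. It has exactly $n$ points, and $\lambda(X)\leq3\sqrt\lambda\leq\lambda$ by Observation~\ref{obs:union}. Finally,
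$$c_p(X)\gtrsim\Big(1+\frac{\log\lambda}{q}\Big)\Big(\frac{\log n}{\log\lambda}\Big)^{1/q}\geq q^{-1/q}D_p(n,\lambda)\geq\frac12D_p(n,\lambda).\qedhere$$
\end{proof}

\section{Upper bound}
\label{sec:UB}

It remains to prove Theorem~\ref{thm:main}(b). The bound $c_p(X)\lesssim(\log n)^{1/p}(\log\lambda)^{1-1/p}$ is due to \cite{KLMN05}. We follow their proof, gluing the scales with cutoff functions as in \cite{Lee05}. The gain comes from the fact that an event of probability $e^{-p}$ costs only a constant factor in the $L_p$ norm. This fact underlies \cite{Mat97}, and is also used for random zero sets in \cite{CNR24}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By \eqref{eq:monotone}, we may assume that $p\geq2$, so that $q=p$. For each $i\in\Z$, let $P_i$ be a random partition of $X$ from Lemma~\ref{lem:partition} with $\Delta=2^i$. We use $N=X$ with probability $1/2$, and otherwise the set $N$ that gives \eqref{eq:paddingnet}. Give the clusters independent uniform signs $\sigma_i$, and put
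$$\phi_i(x)=\sigma_i(P_i(x))\min\{2^i,\partial_{P_i}(x)\}.$$
Then $|\phi_i|\leq2^i$, and $\phi_i$ is $2$-Lipschitz by Observation~\ref{obs:signs}.

For $t\in[0,\log n]$, let $R_t(x)=\min\{r\geq0:|B(x,r)|\geq e^t\}$. This is a $1$-Lipschitz function of $x$. Fix a $16$-Lipschitz function $\psi:[0,\infty)\to[0,1]$ that equals $1$ on $[1/8,4]$ and vanishes outside $(1/16,8)$, and set
$$f_{t,i}(x)=\psi\big(2^{-i}R_t(x)\big)\,\phi_i(x).$$
These random functions define a map $f$ from $X$ into an $L_p$ space, with
$$\|f(x)-f(y)\|_p^p=\int_0^{\log n}\sum_{i\in\Z}\E\,|f_{t,i}(x)-f_{t,i}(y)|^p\,dt.$$
Each $f_{t,i}$ is $18$-Lipschitz. For fixed $t$ and $x$, the factor $\psi(2^{-i}R_t(x))$ is nonzero for at most seven values of $i$. Hence
\begin{equation}\label{eq:lip}
\|f\|_\Lip\leq18\,(14\log n)^{1/p}\lesssim(\log n)^{1/p}.
\end{equation}

Now fix $x\neq y$. Choose $i$ so that $\Delta=2^i$ satisfies $\Delta<d(x,y)\leq2\Delta$. By symmetry, we may assume that $|B(x,\Delta/8)|\leq|B(y,\Delta/8)|$. These two balls are disjoint and lie in $B(x,4\Delta)$, so
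$$\gamma:=\log\frac{|B(x,4\Delta)|}{|B(x,\Delta/8)|}\geq\log2.$$
Put $W=\min\{\gamma,4\log\lambda\}$ and $s=\Delta/(8(1+W/p))$. By Lemma~\ref{lem:partition}, for at least one of the two choices of $N$, the event $\partial_{P_i}(x)>s$ has probability at least $e^{-8sW/\Delta}\geq e^{-p}$. Therefore
$$\E\,|\phi_i(x)|^p\geq\tfrac12\,e^{-p}s^p.$$

The values of $t$ with $|B(x,\Delta/8)|<e^t\leq|B(x,4\Delta)|$ form an interval of length $\gamma$ in $[0,\log n]$. For each such $t$ we have $\Delta/8<R_t(x)\leq4\Delta$, and so $f_{t,i}(x)=\phi_i(x)$. Since $P_i(x)\neq P_i(y)$, the random variable $f_{t,i}(y)$ has mean zero conditioned on $P_i$ and on the sign of $P_i(x)$. Jensen's inequality then gives $\E\,|f_{t,i}(x)-f_{t,i}(y)|^p\geq\E\,|\phi_i(x)|^p$. Integrating over these $t$, we obtain
$$\|f(x)-f(y)\|_p\gtrsim\frac{\gamma^{1/p}}{1+W/p}\,d(x,y).$$
Finally, $1+W/p\leq1+\gamma\leq3\gamma$ and $W\leq4\log\lambda$, so
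$$\|f(x)-f(y)\|_p\gtrsim\frac{d(x,y)}{(1+W/p)^{1-1/p}}\gtrsim\frac{d(x,y)}{(1+(\log\lambda)/p)^{1-1/p}}.$$
Together with \eqref{eq:lip}, this shows that $c_p(X)\lesssim D_p(n,\lambda)$.
\end{proof}

\end{document}
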